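\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RR}{\mathcal R}
\newcommand{\Sk}{\mathcal S}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}

\title{The collapsed phase of the self-attracting self-avoiding walk
on spread-out lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a self-avoiding walk on $\Z^d$, $d\ge2$, with steps of range
$L\ge48$ and a finite-range attraction, collapses at low temperature: a walk
with $n$ monomers has diameter of order $n^{1/d}$. We also show that the
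logarithm of its partition function has a negative correction of exact order
$n^{1-1/d}$. Two applications follow: (i) for nearest-neighbour contacts, the
walk nearly fills a cube, and (ii) the force needed to unfold the walk is of
the order of the inverse temperature.
\end{abstract}

{\em Keywords and phrases}: self-intersections, self-avoiding walk, polymer
collapse, Peierls argument, Shearer's inequality.

{\em AMS subject classification numbers}: 60K35, 82B41, 82D60.

{\em Running head}: Collapse of the self-attracting self-avoiding walk.

\section{Introduction}
This paper deals with the folding of a walk on $\Z^d$, $d\ge2$, which is
rewarded for coming close to itself, but may not visit a site twice. Fix an
integer $L$, and call {\em step} a pair of sites with
$1\le|x-y|_\infty\le L$. A {\em walk} with $n$ monomers is a sequence of
distinct sites $S_1=0,S_2,\dots,S_n$ in which consecutive sites form a step.
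Its range is $\RR_n$, and its local time $l_n$ is the indicator of $\RR_n$.
Let $J\ge0$ be an even function on $\Z^d$ with finite support, which vanishes
at $0$ and is positive at the $2d$ unit vectors. The polymer measure gives to
each walk the probability
\begin{equation}\label{model}
P_{n,\beta}(S)=\frac{e^{\beta I_n}}{Z_n(\beta)},\qquad\text{where}\qquad
I_n=\sum_{x,y\in\Z^d}J(x-y)\,l_n(x)\,l_n(y).
\end{equation}
When $J$ is the indicator of the steps, this is the interacting self-avoiding
walk on the spread-out lattice of range $L$.

Our starting point is the work of Asselah~\cite{A} on the self-intersection
local time $\sum_x l_n^2(x)$ of simple random walk in $\Z^3$. There, for large
$y$, the cost of making this sum exceed $ny$ is shown to be of order
$n^{1/3}$. This is the cost of folding the walk into a ball whose volume is
proportional to $n$, and heavily visited sites play no part (see \cite{Chen}
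for later developments). The question from polymer physics behind such
estimates is whether a chain folds in this way by itself, once close
encounters are rewarded. Some excluded volume is then necessary, since
otherwise the walk sits on a bounded set~\cite{HK}. One is led to
\eqref{model}, a model which goes back to Orr~\cite{Orr}. For large $\beta$,
it is expected to be in a {\em collapsed phase}, where the diameter is of
order $n^{1/d}$ (see \cite{HK} and Chapter~6 of \cite{dH}), and where
$\log Z_n$ contains a negative term of surface order~\cite{OPB}.

The difficulty appears as soon as one tries a Peierls argument. With
$\|J\|=\sum_xJ(x)$, we have
\begin{equation}\label{energy}
I_n=\|J\|\,n-H(\RR_n),\qquad\text{where}\qquad
H(A)=\sum_{x\in A,\ y\notin A}J(x-y).
\end{equation}
Thus, the range is an Ising droplet, weighted by its number of Hamiltonian
paths. This number is exponential in the volume however large $\beta$ is, and
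it depends on the shape in a non-local way. We know of no convergent expansion
for it, so that Pirogov--Sinai theory~\cite{PS} is not available. Yet one has
to show that no shape gains an entropy comparable to $\beta$ times its surface.
Let $\Xi(\Lambda)$ be the partition function of a dense polymer in a region
$\Lambda$, at the critical fugacity and without the surface energy. What one
needs reads, roughly,
\begin{equation}\label{need}
|\log\Xi(\Lambda)|\le\epsilon\beta\,|\partial\Lambda|
\qquad\text{for every }\Lambda,
\end{equation}
with $\epsilon$ small. An estimate for boxes is not enough. Indeed, cutting a
ball of radius $r$ into boxes multiplies its surface by a factor of order
$\log r$, which ruins the bound for large $r$.

We obtain \eqref{need} with no information on the correlations in the dense
phase. The argument has two parts.
\begin{itemize}
\item Shearer's entropy inequality, applied to a dense polymer in a very large
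box, bounds $\Xi(V)$ from below for {\em every} shape $V$.
\item Dense configurations on the two sides of an interface can be sewn into a
single chain, at a cost per unit area which does not depend on $\beta$. Hence,
a lower bound for the complement of $\Lambda$ is an upper bound for $\Lambda$.
\end{itemize}

Our main result is the existence of the collapsed phase. Diameters are measured
in the sup norm.
\begin{theorem}\label{main}
Let $d\ge2$ and $L\ge48$. There are positive constants $c,C,\beta_0$, depending
on $d,L,J$ only, such that for each $\beta\ge\beta_0$ there is a number
$f(\beta)$ for which, when $n$ is large enough,
\begin{equation}\label{surface}
\exp\big(-C\beta n^{1-1/d}\big)\le e^{-f(\beta)n}Z_n(\beta)\le
\exp\big(-c\beta n^{1-1/d}\big).
\end{equation}
Moreover, for $n$ large enough and all $t\ge Cn^{1/d}$,
\begin{equation}\label{diameter}
P_{n,\beta}\big(\diam\RR_n\ge t\big)\le\exp(-c\beta t).
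\end{equation}
\end{theorem}
Since $\diam\RR_n\ge n^{1/d}-1$ for every walk, the size exponent is exactly
$1/d$.

\begin{remark}
At $\beta=0$, submultiplicativity gives $Z_{n+1}\ge e^{fn}$, where $e^f$ is
the connective constant. Thus, \eqref{surface} separates low temperatures from
the ordinary self-avoiding walk. We do not locate the transition. Nor do we
treat nearest-neighbour steps. The condition on $L$ is used only in the sewing
Lemma~\ref{sew}, which is false on a bipartite graph, where a cycle has as many
even sites as odd ones.
\end{remark}

To our knowledge, the collapsed phase of a self-avoiding walk had been
established only for directed or prudent models. For the partially directed
walk in the plane, see Carmona, Nguyen \& P\'etr\'elis~\cite{CNP} and Legrand
\& P\'etr\'elis~\cite{LP}; for the prudent walk, P\'etr\'elis \&
Torri~\cite{PT}; and for a partially directed model in dimension three, the
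recent preprint~\cite{3d}. Weak attraction in high dimensions is studied by
Ueltschi~\cite{U}, Hammond \& Helmuth~\cite{HH}, and Bauerschmidt, Slade \&
Wallace~\cite{BSW}. Finally, Berestycki \& Yadin~\cite{BY} and Biskup \&
Procaccia~\cite{BP} penalize the boundary of the range of a random walk with no
excluded volume. There, the diameter is of order $n^{1/(d+1)}$, the density
diverges, and the entropy is given by a Dirichlet eigenvalue.

Our estimates have two applications. The first one identifies the surface term
and the shape of the globule when the temperature is very low.
\begin{proposition}\label{shape}
Let $d\ge2$, $L\ge48$, and let $J$ be the indicator of the unit vectors. Given
$\delta>0$, for $\beta$ large enough, and then $n$ large enough,
\[
\big|\log Z_n(\beta)-f(\beta)n+2d\beta n^{1-1/d}\big|\le
\delta\beta n^{1-1/d}.
\]
Also, with $P_{n,\beta}$-probability at least $1-\exp(-n^{1-1/d})$, there is a
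cube $Q\subset\Z^d$ such that $|\RR_n\triangle Q|\le\delta n$.
\end{proposition}

In the second one, we pull the end of the walk. Let $P^\lambda_{n,\beta}$ be
the probability proportional to $\exp(\lambda S_n\cdot e_1)P_{n,\beta}$. The
ordinary self-avoiding walk is stretched by any positive force~\cite{Beaton}.
The globule is not.
\begin{proposition}\label{pull}
In the setting of Theorem~\ref{main}, there are positive constants $c',C'$ such
that for $\beta\ge\beta_0$ and $n$ large enough:
\begin{itemize}
\item if $0\le\lambda\le c'\beta$, then
$P^\lambda_{n,\beta}(\diam\RR_n\ge t)\le e^{-c'\beta t}$ for all
$t\ge C'n^{1/d}$;
\item if $\lambda\ge C'\beta$, then
$P^\lambda_{n,\beta}(S_n\cdot e_1\le n/2)\le e^{-\beta n}$.
\end{itemize}
\end{proposition}

Theorem~\ref{main} is proved in Section~\ref{sec-main}, where
Subsection~\ref{sec-dense} contains the precise form of \eqref{need}.
Section~\ref{sec-app} deals with the two applications. The Appendix contains
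the proofs of three deterministic lemmas: on sewing, on contours, and on
covering a set by cubes.

\section{Proof of Theorem~\ref{main}}\label{sec-main}
Constants $c,C$ depend on $d,L,J$ only, and may change from line to line. We
often use that $H(A)=H(A^c)$, that $H(A\cup A')\le H(A)+H(A')$, and that
$H(A)\le\|J\||A|$.

Set $\ell=\lfloor L/3\rfloor$, and fix a multiple $w$ of $\ell$ which exceeds
both $3L$ and the range of $J$. The {\em blocks} are the cubes
$wa+\{0,\dots,w-1\}^d$, $a\in\Z^d$. Two blocks are {\em adjacent} if their
indices are at sup distance one. A {\em region} is a union of blocks, and
connectedness of regions refers to this adjacency. For a region $\Gamma$, we
write $|\Gamma|$ for its number of sites, $\#\Gamma$ for its number of blocks,
$\Gamma^+$ for its union with all adjacent blocks, and $\partial\Gamma$ for the
union of its blocks which are adjacent to $\Gamma^c$. There are at most
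$e^{Ck}$ connected regions with $k$ blocks containing a given block, and the
complement of each has at most $3^dk$ components.

A {\em polygon} is a cycle whose edges are steps. A {\em path system} is a
finite family of disjoint paths whose edges are steps, single vertices being
allowed. Its {\em ends} are its vertices of degree at most one. In expressions
such as $|\omega|$, $H(\omega)$ or $\Lambda\setminus\omega$, a graph $\omega$
stands for its set of vertices. The next two lemmas are proved in the Appendix.

\begin{lemma}[Sewing]\label{sew}
Let $\Gamma$ be a non-empty finite connected region. To each path system
$\omega$ with all its ends in $\Gamma$, one can associate a polygon with vertex
set $\omega\cup\Gamma$, in such a way that each polygon has at most
$e^{C\#\Gamma}$ preimages.
\end{lemma}

We now define contours. Let $A\subset\Z^d$, and let $\Sk$ be a non-empty
connected region whose union with the blocks meeting $A$ is connected. A block
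$Q$ is {\em full} if $Q\subset A$, {\em mixed} if $Q^+$ meets both $A$ and
$A^c$, and {\em deep} if $Q^+\cap A=\emptyset$ and $Q\not\subset\Sk$. Consider
the union of $\Sk$ and of the blocks which are not full, and let $D$ be its
component containing $\Sk$. Let $V$ be the union of the deep blocks of $D$. The
{\em contour} of $(A,\Sk)$ is $\Gamma=D\setminus V$.

\begin{lemma}\label{contour}
There is a constant $c_0>0$ such that the following holds.
\begin{itemize}
\item[(i)] $\Gamma$ is connected and contains $\Sk$. Also $V^+\subset D$, so
that $V$ and $D^c$ are unions of components of $\Gamma^c$.
\item[(ii)] The blocks of $D^+\setminus D$ are full, and
$H(A)=H(D\setminus A)+H(D^c\setminus A)$.
\item[(iii)] The blocks of $\Gamma\setminus\Sk$ are mixed, and
$H(D\setminus A)$ is at least $c_0$ times the number of mixed blocks of
$\Gamma$.
\end{itemize}
\end{lemma}

In Section~\ref{sec-dense}, we construct the critical fugacity. The two bounds
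in \eqref{surface} are proved in Sections~\ref{sec-upper} and~\ref{sec-lower},
and the bound on the diameter in Section~\ref{sec-diam}.

\subsection{Estimates for the dense phase}\label{sec-dense}
Let $\Lambda\subset\Z^d$ be finite. A {\em pattern} in $\Lambda$ is a path
system, possibly empty, with no isolated vertex and no end in $\Lambda$, all of
whose edges meet $\Lambda$. For a fugacity $z>0$, we set
\[
W_{\Lambda,z}(\sigma)=z^{|\sigma\cap\Lambda|}\,
e^{-\beta H(\Lambda\setminus\sigma)},\qquad
\Xi_z(\Lambda)=\sum_{\sigma\text{ pattern in }\Lambda}W_{\Lambda,z}(\sigma).
\]
In other words, the energy is computed as if $\Lambda^c$ were occupied.

We denote the Shannon entropy by $\Ent$, and recall two facts. For a law $\nu$
on a finite set with positive weights $W$,
\begin{equation}\label{gibbs}
\Ent(\nu)+\nu[\log W]\le\log\sum W,
\end{equation}
with equality when $\nu$ is proportional to $W$. Shearer's
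inequality~\cite{CGFS} states that if $(X_x)_{x\in I}$ is a finite family of
discrete variables, and if each $x\in I$ belongs to at least $k$ of the sets
$U_1,\dots,U_m\subset I$, then
$k\Ent((X_x)_{x\in I})\le\sum_i\Ent((X_x)_{x\in U_i})$.

\begin{lemma}\label{dense}
There is a constant $z_0\in(0,1)$ such that for each small enough $\epsilon>0$,
and each $\beta$ larger than some $\beta(\epsilon)\ge1/\epsilon$, there is
$z\in[z_0,1]$ with the following properties.
\begin{itemize}
\item[(a)] For each finite $V\subset\Z^d$, there is a law $\nu$ on the patterns
in $V$, under which each site of $V$ is vacant with probability $\epsilon$,
and such that
\[
\Ent(\nu)+\nu[\log W_{V,z}]\ge-\epsilon\beta H(V).
\]
\item[(b)] If $\Gamma$ is a finite connected region, and $\Lambda$ is a union
of finite components of $\Gamma^c$, then
$\log\Xi_z(\Lambda)\le C\epsilon\beta\,\#\Gamma$.
\end{itemize}
\end{lemma}

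\noindent{\em Proof.}
\step{1} We choose the fugacity. Let $B_N$ be a cube of $N^d$ blocks, and call
$\partial B_N$ its {\em frame}. Consider the polygons $\pi$ with
$\partial B_N\subset\pi\subset B_N$, with the weights
$z^{|\pi|}e^{-\beta H(B_N\setminus\pi)}$, and let $Y_N(z)$ be the sum of these
weights. There are at most $K^{|B_N|}$ such polygons, with $K=K(d,L)$. By
Lemma~\ref{sew}, one of them has vertex set $\partial B_N$, and another has
vertex set $B_N$. Hence, locally uniformly in $z$,
\begin{equation}\label{two}
Y_N(z)\ge e^{-o(|B_N|)}\qquad\text{and}\qquad Y_N(z)\ge z^{|B_N|}.
\end{equation}
For $z=z_0:=(2K)^{-4}$, the first bound shows that $|\pi|\le|B_N|/4$ with
probability tending to one. For $z=z_1:=(2K)^{2/\epsilon}$, the second bound
shows that $|\pi|\ge(1-\epsilon/2)|B_N|$ with probability tending to one. Thus,
for $N$ large, there is $z_N\in[z_0,z_1]$ such that the corresponding law
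$\mu_N$ satisfies
\begin{equation}\label{vacancy}
\mu_N\big[|B_N\setminus\pi|\big]=\epsilon|B_N|.
\end{equation}
From now on, $N$ runs along a subsequence for which
\[
z_N\to z\qquad\text{and}\qquad |B_N|^{-1}\log Y_N(z_N)\to p.
\]
By \eqref{two}, we have $p\ge\max(0,\log z)$.

\step{2} We show that (a) holds in the form
\begin{equation}\label{LB}
\log\Xi_z(V)\ge\Ent(\nu)+\nu[\log W_{V,z}]\ge p|V|-\epsilon\beta H(V).
\end{equation}
Fix $V$. Let $\mathcal T_N$ be the set of $a\in\Z^d$ with
$V+a\subset B_N\setminus\partial B_N$, so that $|\mathcal T_N|\sim|B_N|$. Let
$X_x$ be the set of edges of $\pi$ at $x$. For $a\in\mathcal T_N$, the edges of
$\pi$ meeting $V+a$ form a pattern in $V+a$. Indeed, they do not include the
edges at a corner of $B_N$, and so they contain no cycle. This pattern carries
the same information as $(X_x)_{x\in V+a}$. Let $\nu_N$ be the law of its
translate by $-a$, where $\pi$ has law $\mu_N$, and $a$ is independent and
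uniform on $\mathcal T_N$.

All but $o(|B_N|)$ sites of $B_N$ belong to exactly $|V|$ of the sets $V+a$,
and each $X_x$ has bounded entropy. By Shearer's inequality and the concavity
of entropy,
\[
\Ent(\nu_N)\ge\frac{|V|}{|B_N|}\Ent(\mu_N)-o(1).
\]
Next, set $h_x=\sum_{y\notin B_N\setminus\pi}J(x-y)$ for
$x\in B_N\setminus\pi$, and $h_x=0$ for $x\in\pi$. Then
$H(B_N\setminus\pi)=\sum_{x\in B_N}h_x$, and for $U\subset B_N$,
\[
H(U\setminus\pi)\le\sum_{x\in U}h_x+
\sum_{x\in U\setminus\pi}\ \sum_{y\notin U}J(x-y).
\]
We take $U=V+a$, and average over $a$ and $\pi$. By \eqref{vacancy}, the mean
of the double sum tends to $\epsilon H(V)$. Therefore,
\[
\nu_N[\log W_{V,z_N}]\ge\frac{|V|}{|B_N|}\,
\mu_N\big[|\pi|\log z_N-\beta H(B_N\setminus\pi)\big]
-\epsilon\beta H(V)-o(1).
\]
We add the bounds on entropy and weight, and use the equality case of
\eqref{gibbs} for $\mu_N$. Any limit point $\nu$ of $\nu_N$ then satisfies
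\eqref{LB}. By \eqref{vacancy}, it leaves each site vacant with probability
$\epsilon$.

\step{3} We show that $p=0$, which gives both (a) and $z\le1$. Assume that
$p>0$, and fix $N$ so large that $z_N\ge ze^{-p}$. By \eqref{LB}, for {\em all}
finite $V$,
\begin{equation}\label{LBN}
\Xi_{z_N}(V)\ge e^{-p|V|}\,\Xi_z(V)\ge e^{-\epsilon\beta H(V)}.
\end{equation}
Let $x\in B_N$, let $\pi$ be a polygon which avoids $x$, and set
$A=\pi\cup B_N^c$. Move from the block of $x$ in the direction $e_1$, and let
$\Sk$ be the first block $Q$ such that $Q^+$ meets $A$. This block is mixed,
and no block encountered is full. Thus, the sets $D,V,\Gamma$ associated with
$(A,\Sk)$ satisfy
\[
x\in D\subset B_N\setminus\partial B_N\qquad\text{and}\qquad
H(D\setminus A)\ge c_0\#\Gamma.
\]

Fix a possible value of $(\Gamma,V)$, with $k=\#\Gamma$. The region
$\Gamma'=D^+\setminus V$ is connected, lies in $B_N$, and has at most $3^dk$
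blocks. Take a polygon $\pi$ which gives $(\Gamma,V)$, and a pattern $\sigma$
in $V$. They are disjoint, since $\sigma\subset V^+$ and $\pi$ avoids $V^+$.
The blocks of $D^+\setminus D$ are full and $w>3L$, so $\pi$ has an edge inside
one of them. We delete this edge, and sew the resulting path together with
$\sigma$ along $\Gamma'$. We obtain a polygon $\pi'$ which contains the frame,
and whose vacant set in $B_N$ is $(D^c\setminus A)\cup(V\setminus\sigma)$. By
Lemma~\ref{contour}(ii), the weight of $\pi'$ is at least that of $\pi$ times
\[
z_0^{|\Gamma|}\,e^{c_0\beta k}\,W_{V,z_N}(\sigma).
\]
The map $(\pi,\sigma)\mapsto\pi'$ is at most $e^{Ck}$-to-one. We sum over
$\pi$ and $\sigma$, and use \eqref{LBN} with $H(V)\le Ck$. Thus, the
$\mu_N$-probability of $(\Gamma,V)$ is at most
$\exp((C+C\epsilon\beta-c_0\beta)k)$.

Now, $V$ is a union of finite components of $\Gamma^c$, so $x$ lies in the
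smallest box containing $\Gamma$. Hence, there are at most $e^{Ck}$ pairs
$(\Gamma,V)$ with $\#\Gamma=k$. For $\epsilon$ small and $\beta$ large,
\[
\mu_N(x\notin\pi)\le\sum_{k\ge1}e^{-c_0\beta k/2}\le\epsilon/2 .
\]
This holds for every $x\in B_N$, and contradicts \eqref{vacancy}.

\step{4} We prove (b). Let $k=\#\Gamma$. The region $\Gamma\cup\Lambda$ fits in
a cube of $k^d$ blocks. We place periodically
$M=\lfloor(N-2)/k\rfloor^d$ disjoint translates $\Gamma_i\cup\Lambda_i$ of it
inside the frame of $B_N$. Fix a block of $\Gamma$, and draw through its
translates the lines of blocks of $B_N$ parallel to $e_1$. Let $G_N$ be the
union of the frame, of the $\Gamma_i$, and of the parts of these lines outside
$\bigcup_i\Lambda_i$. A line can enter or leave $\Lambda_i$ only through
$\Gamma_i$, so $G_N$ is connected. Also, $\#G_N\le CkM$ for $N$ large. Finally,
set
\[
V_N=B_N\setminus\Big(G_N\cup\bigcup_i\Lambda_i\Big).
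\]
Every block which is adjacent to one of the regions
$V_N,\Lambda_1,\dots,\Lambda_M$, and outside that region, belongs to $G_N$.
Choose a pattern in each of these regions. Since $w>2L$, the patterns are
disjoint, and they form a path system with ends in $G_N$. Sewing along $G_N$
gives
\[
\Xi_{z_N}(\Lambda)^M\;\Xi_{z_N}(V_N)\le e^{CkM}\,Y_N(z_N).
\]
By Step 3, $\log Y_N(z_N)=o(M)$. By \eqref{LB}, and since $z_N\to z$,
\[
\log\Xi_{z_N}(V_N)\ge\log\Xi_z(V_N)-o(M)\ge-C\epsilon\beta kM-o(M).
\]
We take logarithms, divide by $M$, and let $N\to\infty$. This yields
$\log\Xi_z(\Lambda)\le C(1+\epsilon\beta)k$, and $\epsilon\beta\ge1$.
\hfill$\square$

\medskip
In the sequel, $\epsilon$ is small, $\beta\ge\beta(\epsilon)$, and $z$ is given
by Lemma~\ref{dense}. We set $\eta=\epsilon^{1/2}$. For a path system, a
polygon or a walk, we define
\[
W(\omega)=z^{|\omega|}e^{-\beta H(\omega)}.
\]
Let $a_n$ be the total weight of the walks with $n$ monomers. By
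\eqref{energy}, $P_{n,\beta}=W/a_n$ and
\[
a_n=e^{-f(\beta)n}Z_n(\beta),\qquad\text{with}\qquad
f(\beta)=\beta\|J\|-\log z .
\]
Once \eqref{surface} is proved, $f(\beta)=\lim n^{-1}\log Z_n(\beta)$, so $z$
does not depend on the choices made above.

\subsection{Proof of the upper bound in \eqref{surface}}\label{sec-upper}
Let $\Sk$ be a finite connected region. We say that a path system $\omega$ is
{\em attached} to $\Sk$ if its ends lie in $\Sk$, and if $\Sk^+$ meets the
infinite component of the blocks which avoid $\omega$. In this case, the set
$D$ associated with $(\omega,\Sk)$ has a finite complement. We define the
finite set
\[
\hat\omega=\omega\cup D^c,\qquad\text{so that}\qquad
H(\hat\omega)=H(D\setminus\omega).
\]
It is obtained from $\omega$ by filling the holes which lie outside $D$.

\begin{lemma}\label{peierls}
For each non-empty finite connected region $\Sk$,
\[
\sum_{\omega\text{ attached to }\Sk}W(\omega)\,
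e^{(1-\eta)\beta H(\hat\omega)}\le\exp(C\epsilon\beta\,\#\Sk).
\]
\end{lemma}
\begin{proof}
Fix the contour $\Gamma$, with $k=\#\Gamma$. Fix also $\Lambda=D^c$, and the
vertices and edges of $\omega$ inside $\Gamma$. For a given $k$, there are at
most $e^{Ck}$ such choices. As $\omega$ avoids $V$, it is now determined by its
edges meeting $\Lambda$, and these form a pattern $\sigma$ in $\Lambda$. By
Lemma~\ref{contour}, and since $z\le1$,
\[
W(\omega)\le e^{-\beta H(\hat\omega)}\,W_{\Lambda,z}(\sigma)
\qquad\text{and}\qquad H(\hat\omega)\ge c_0(k-\#\Sk).
\]
By Lemma~\ref{dense}(b), our sum is at most
\[
\sum_{k\ge\#\Sk}\exp\big(C\epsilon\beta k-c_0\eta\beta(k-\#\Sk)\big).
\]
For $\epsilon$ small, this series is at most twice its first term.
\end{proof}

Consider now a walk $\omega$ with $n$ monomers. Its {\em hull} $F$ is the
complement of the infinite component of the blocks which avoid $\omega$. Both
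$F$ and $F^c$ are connected, so $\partial F$ is connected (see
Section~\ref{app-contour}). Each block of $\partial F$ meets $\omega$, and is
mixed. Let $\Delta$ be the {\em extent} of $F$, that is, the largest number of
layers of blocks that $F$ meets in a coordinate direction. Each such layer
meets $\partial F$. Using also the Loomis--Whitney inequality, we have
\begin{equation}\label{iso}
\#\partial F\ge\Delta\ge\frac{\diam\omega}{w},\qquad\text{and}\qquad
\#\partial F\ge(\#F)^{1-1/d}\ge c\,n^{1-1/d}.
\end{equation}

Let $\Sk$ consist of $\partial F$ and of two segments of blocks, parallel to
$e_1$, joining the two ends of $\omega$ to $\partial F$. Then $\omega$ is
attached to $\Sk$, and we define $\hat\omega$ accordingly. We have
$0\in\Sk$ and $\#\Sk\le3\#\partial F$, and by Lemma~\ref{contour}(iii),
\begin{equation}\label{hat}
H(\hat\omega)\ge c_0\#\partial F\ge c_0\#\Sk/3 .
\end{equation}
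We apply Lemma~\ref{peierls} for each value of $\Sk$. Summing over the walks of
all lengths, we obtain, for $\epsilon$ small,
\begin{equation}\label{key}
\sum_\omega W(\omega)\,e^{(1-2\eta)\beta H(\hat\omega)}\le
\sum_{k\ge1}\exp\big(C\epsilon\beta k-c_0\eta\beta k/3\big)\le1 .
\end{equation}
With \eqref{iso} and \eqref{hat}, this gives
$a_n\le\exp(-c\beta n^{1-1/d})$.

\subsection{Proof of the lower bound in \eqref{surface}}\label{sec-lower}
We count polygons up to translations by $w\Z^d$. Let $\Pi(j,m)$ be the sum of
$W(\pi_1)\cdots W(\pi_j)$ over the $j$-tuples of polygons having $m$ vertices
in all, with $\Pi(0,0)=1$. Note that
$\Pi(j+j',m+m')\ge\Pi(j,m)\Pi(j',m')$. We first build one droplet.

\begin{lemma}\label{drop}
Let $B$ be a cube of $r^d$ blocks, $r\ge3$. There is an integer $m$ with
$(1-2\epsilon)|B|\le m\le|B|$, such that
\[
\Pi(1,m)\ge\exp\big(-\beta H(B)-C\epsilon\beta r^{d-1}\big).
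\]
\end{lemma}
\begin{proof}
Let $V=B\setminus\partial B$, and let $\nu$ be given by Lemma~\ref{dense}(a).
Let $\mathcal G$ be the set of patterns in $V$ with at most $2\epsilon|V|$
vacant sites, and let $\Xi'$ be their total weight. By Markov's inequality,
$\nu(\mathcal G)\ge1/2$. We apply \eqref{gibbs} to $\nu$ conditioned on
$\mathcal G$ and on its complement, and get
\[
-\epsilon\beta H(V)\le\log2+\nu(\mathcal G)\log\Xi'
+\nu(\mathcal G^c)\log\Xi_z(V).
\]
By Lemma~\ref{dense}(b), it follows that
$\log\Xi'\ge-C\epsilon\beta r^{d-1}$. Now, sew each $\sigma\in\mathcal G$ along
$\partial B$. The resulting polygon has vertex set
$B\setminus(V\setminus\sigma)$, so its energy is at most
$H(B)+H(V\setminus\sigma)$. Two different polygons obtained in this way are not
translates of each other. The sewing, the factor $z^{|\partial B|}$, and the
choice of the best value of $m$ cost at most $e^{Cr^{d-1}}$ together.
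\end{proof}

The next lemma completes any family of polygons into a walk of prescribed
length.
\begin{lemma}\label{complete}
There is a constant $C_1$ such that, if $n\ge2$, $j\ge0$ and
$n-m\ge C_1(j+\log n)$, then
\[
\Pi(j,m)\le a_n\exp\Big(C\beta(n-m)^{1-1/d}+C\beta(j+\log n)\log n\Big).
\]
\end{lemma}
\begin{proof}
Set $v=(5w)^d$. We first show that for $j\ge1$ and $m\le n-vj$,
\begin{equation}\label{chain}
\Pi(j,m)\le(Cn)^j\,e^{C\beta(n-m)}\,a_n .
\end{equation}
Two polygons $\pi,\pi'$ are merged as follows, left and right referring to
$e_1$. Let $Q$ be a rightmost block meeting $\pi$. Translate $\pi'$ so that one
of the leftmost blocks meeting it is $Q+we_1$. Delete from each polygon an edge
which meets the chosen block, and sew the two paths along $(Q^+)^+$. This adds
at most $v$ vertices. If the result has at most $n$ vertices, it has at most
$Cn$ preimages.

We merge $\pi_1,\dots,\pi_j$ one after the other. Then, we delete an edge at a
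rightmost vertex, and continue from this vertex by unit steps to the right,
until there are $n$ vertices. Finally, we translate the other end to the
origin. The whole map is at most $(Cn)^j$-to-one, and each of the $n-m$ added
vertices costs at most a factor $z_0^{-1}e^{\beta\|J\|}$. This proves
\eqref{chain}.

Next, let $u\ge v$. Apply Lemma~\ref{drop} to the largest cube of blocks having
at most $u$ sites. Subtract from $u$ the size of the droplet, and repeat until
the remainder is less than $v$. The remainders decrease geometrically. Thus,
there are $1\le j'\le C\log u$ and $m'\in[u-v,u]$ with
\[
\Pi(j',m')\ge\exp\big(-C\beta u^{1-1/d}\big).
\]
We choose $u=n-m-v(j+\lceil C\log n\rceil)$, which is at least $v$ if $C_1$ is
large. It remains to apply \eqref{chain} to $\Pi(j+j',m+m')$.
\end{proof}

With $j=m=0$, Lemma~\ref{complete} gives $a_n\ge\exp(-C\beta n^{1-1/d})$ for
$n$ large. The proof of \eqref{surface} is complete.

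\subsection{Proof of \eqref{diameter}}\label{sec-diam}
By \eqref{hat}, \eqref{key} and the lower bound on $a_n$, there is a constant
$C_2$ such that
\begin{equation}\label{bigsurface}
P_{n,\beta}(\#\partial F\ge s)\le e^{-c_0\beta s/4}\qquad\text{for all }
s\ge C_2n^{1-1/d}.
\end{equation}
We take $s=\max(C_2n^{1-1/d},t/w)$, and use \eqref{iso}. We are left with the
walks of diameter at least $t$ for which $\#\partial F<C_2n^{1-1/d}$, and hence
$\#F\le Cn$. In dimension two, there is no such walk when $t/\sqrt n$ is large.
In higher dimensions, we still have to exclude long thin parts. The following
lemma, proved in the Appendix, separates these from the rest.

\begin{lemma}\label{cover}
For each $\delta\in(0,1)$, there is $C_\delta$ with the following property.
Let $F$ be the hull of a walk, with extent $\Delta\ge C_\delta(\#F)^{1/d}$.
There are cubes of blocks $K_1,\dots,K_j$, with $0\le j\le C_\delta\log\#F$,
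such that each $K_i$ meets $\partial F$, and the $K_i^+$ are disjoint. There
are connected regions $T_i\subset K_i^+$, such that $T_i$ contains
$F\cap K_i^+\setminus K_i$ and the ends of the walk which lie in $K_i$.
Finally, with $K=\bigcup K_i$, $T=\bigcup T_i$ and
$s=\#(\partial F\setminus K)$,
\begin{equation}\label{covering}
s\ge\Delta/2,\qquad \big(\#(F\setminus K)\big)^{1-1/d}\le\delta s,\qquad
\#T\le C\delta s .
\end{equation}
\end{lemma}

Let $\delta$ be a small constant, to be fixed at the end. If $t/n^{1/d}$ is
large enough, Lemma~\ref{cover} applies to all the remaining walks. We have
$s\ge t/(2w)$ and $j=O(\log n)$. Thus, $(j+\log n)\log n\le\delta s$ for $n$
large.

\step{1} We estimate the weight of the part outside $K$. The region
$(\partial F\setminus K)\cup T$ is connected. Indeed, $\partial F$ is
connected, meets each $K_i$, and is not contained in $K$; and an excursion into
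$K_i$ of a path in $\partial F$ can be replaced by a path in $T_i$. We join to
this region each end of the walk which lies outside $K$, by a segment of at
most $\Delta$ blocks. We call $\Sk$ the result. For $\delta$ small,
$\#\Sk\le6s$.

Let $\omega'$ be the path system obtained from the walk $\omega$ by deleting
its vertices in $K$. It is attached to $\Sk$, and the $s$ blocks of
$\partial F\setminus K$ are mixed for $\omega'$. By
Lemmas~\ref{contour}(iii) and~\ref{peierls}, for given $\Sk$ and $s$, the total
weight of the possible $\omega'$ is at most
\begin{equation}\label{outer}
\exp\big(C\epsilon\beta s-(1-\eta)c_0\beta s\big)\le\exp(-c_0\beta s/2).
\end{equation}

\step{2} We estimate the weight of the part inside $K$. The edges of $\omega$
meeting $K_i$ form a path system with ends in $T_i$. Sewing it along $T_i$
gives a polygon $\pi_i$ with vertex set $(\omega\cap K_i)\cup T_i$. Different
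cubes do not interact, and a site of $\omega'$ which interacts with $K$ lies in
$T$. Hence,
\begin{equation}\label{split}
W(\omega)\le e^{C\beta\#T}\,W(\omega')\prod_{i=1}^jW(\pi_i).
\end{equation}
Let $m=\sum_i|\pi_i|$. Each block of $\partial F$ meets $\omega$, so
$s\le|\omega'|\le|F\setminus K|$. For $\delta$ small, this gives
\[
s/2\le|\omega'|-|T|\le n-m\le|F\setminus K| .
\]
By Lemma~\ref{complete} and \eqref{covering}, for $n$ large,
\begin{equation}\label{inner}
\Pi(j,m)\le a_n\,e^{C\delta\beta s}.
\end{equation}

\step{3} We sum up. Fix $s$. Everything lies within distance $Cn$ of the
origin, and $\Sk$ and the $T_i$ are connected. Hence, there are at most
$e^{Cs}$ choices for $j$, $m$, $\Sk$, the $K_i$, the $T_i$, and the
translations which put the $\pi_i$ in their places. Given these data, at most
$e^{C\#T}$ walks correspond to the same $(\omega',\pi_1,\dots,\pi_j)$. By
\eqref{outer}, \eqref{split} and \eqref{inner}, the probability of the walks
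under consideration is at most
\[
\sum_{s\ge t/(2w)}\exp\big(Cs+C\delta\beta s-c_0\beta s/2\big).
\]
Here $C$ does not depend on $\delta$. We fix $\delta$ with $C\delta\le c_0/8$,
and take $\beta\ge8C/c_0$. Together with \eqref{bigsurface}, this proves
\eqref{diameter}.

\section{Applications of Section~\ref{sec-main}}\label{sec-app}
\subsection{Proof of Proposition~\ref{shape}}
Here $H(A)$ is the number of nearest-neighbour edges leaving $A$. Let $E$ be
the union of the unit cubes centred at the sites of a finite set $A$. Then
$H(A)$ is the perimeter of $E$ for the surface tension $|\cdot|_1$, whose Wulff
shape is a cube. By Theorem 1.1 of Figalli, Maggi \& Pratelli~\cite{FMP}, there
is a cube $Q\subset\mathbb R^d$ of volume $|A|$, parallel to the axes, with
\begin{equation}\label{fmp}
H(A)\ge2d\,|A|^{1-1/d}
\Big(1+c\,\frac{\operatorname{vol}(E\triangle Q)^2}{|A|^2}\Big).
\end{equation}
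Since $\hat\omega\supset\omega$, it follows from \eqref{key} and \eqref{fmp}
that $a_n\le\exp(-(1-2\eta)2d\beta n^{1-1/d})$.

Conversely, apply Lemma~\ref{drop} to the largest cube of blocks $B$ with
$|B|\le n-C_1(1+\log n)$. We have $H(B)\le2dn^{1-1/d}$, and
$n-m\le3\epsilon n$ for $n$ large. As $\epsilon^{1-1/d}\le\eta$,
Lemma~\ref{complete} with $j=1$ gives
\[
a_n\ge\exp\big(-(2d+C\eta)\beta n^{1-1/d}\big).
\]
Since $\eta$ can be made arbitrarily small by taking $\beta$ large, the first
assertion follows.

Using \eqref{key} once more, we have, for a larger constant $C$,
\[
P_{n,\beta}\big(H(\hat\omega)\ge(2d+C\eta)n^{1-1/d}\big)\le
\exp\big(-\eta\beta n^{1-1/d}\big)\le\exp\big(-n^{1-1/d}\big).
\]
Outside this event, \eqref{fmp} with $A=\hat\omega$ gives
$|\hat\omega\setminus\omega|\le C\eta n$ and
$\operatorname{vol}(E\triangle Q)\le C\eta^{1/2}n$. Replacing $Q$ by
$Q\cap\Z^d$ causes an error of order $n^{1-1/d}$, and the second assertion
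follows.

\subsection{Proof of Proposition~\ref{pull}}
By the symmetry $S\mapsto-S$, the mean of $\exp(\lambda S_n\cdot e_1)$ under
$P_{n,\beta}$ is at least one. Let $c,C$ be as in \eqref{diameter}. For
$0\le\lambda\le c\beta/2$ and $t\ge Cn^{1/d}$,
\[
P^\lambda_{n,\beta}(\diam\RR_n\ge t)\le
\sum_{k\ge t}e^{\lambda k-c\beta k}\le e^{-c\beta t/4}
\]
when $n$ is large. On the other hand, since $a_n\le1$ and $z\ge z_0$, the
straight walk $S_k=(k-1)e_1$ has $P_{n,\beta}$-probability at least
$e^{-C\beta n}$. Hence,
\[
P^\lambda_{n,\beta}(S_n\cdot e_1\le n/2)\le
\exp\big(\lambda n/2-\lambda(n-1)+C\beta n\big),
\]
which is at most $e^{-\beta n}$ when $\lambda/\beta$ and $n$ are large.

\section{Appendix}
The three lemmas proved here involve no probability.

\subsection{Proof of Lemma~\ref{sew}}
We use two classical devices for building tours: the reversal of a segment, and
an Euler circuit along a spanning tree. Divide the blocks of $\Gamma$ into
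{\em cells}, which are cubes of side $\ell\ge16$. Add the sites of
$\Gamma\setminus\omega$ to $\omega$, as paths with one vertex.

First, as long as some cell contains ends of two different paths, we join these
ends by an edge. Afterwards, each cell contains at most two ends.

Secondly, we set aside two sites in each cell, treating the cells in turn.
Orient the current paths. The sites within distance $L$ of the cell form a cube
of side $\ell+2L$. We divide it into $3^d$ boxes of diameter at most $L$. To a
site of the cell which is not an end, we assign the pair of boxes containing
its predecessor and its successor. Since $\ell^d-2>3\cdot9^d$, four sites
receive the same pair. Two of them, $u$ and $u'$, lie on different paths, or
are at least three edges apart on the same path. Let $x,x'$ be their
predecessors, and $y,y'$ their successors. These six sites are distinct, and
$xx'$ and $yy'$ are steps. We remove $u$ and $u'$, and add these two edges. If
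$u,u'$ were on different paths, we get two new paths. If they were on the same
path, we get one path, in which the portion between them is reversed. In both
cases, the degrees of the remaining vertices are unchanged. We call $u$ and
$u'$ the {\em spare} sites of the cell, and regard them as paths with one
vertex.

Thirdly, we build a multigraph whose vertices are the cells, and whose edges
are the paths. A path which is not a spare site joins the cells containing its
two ends. Take a rooted spanning tree of the cells, two cells being adjacent
when their indices are at sup distance one. In each cell other than the root,
the first spare site is an edge from the cell to its parent. The second one is
either another such edge, or a loop. We decide this from the leaves to the
root, so that the degree of the cell is even. The spare sites of the root are
loops, and the degree of the root is then even as well.

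This multigraph is connected, so it has an Euler circuit. When two paths follow
each other at a cell $Q$, their corresponding ends lie in $Q$ or in cells
adjacent to $Q$. They are at distance less than $3\ell\le L$, and we join them.
We obtain a polygon with vertex set $\omega\cup\Gamma$.

All the edges that we have added or removed lie in $\Gamma^+$. Hence, $\omega$
is determined by the polygon together with the vertices and edges of $\omega$
in $\Gamma^+$, for which there are at most $e^{C\#\Gamma}$ choices.

\subsection{Proof of Lemma~\ref{contour}}\label{app-contour}
If a region $F$ and its complement are both connected, then $\partial F$ is
connected. We recall Tim\'ar's proof~\cite{T} of this fact. Assume that
$\partial F$ splits into two non-adjacent parts $X$ and $Y$. In the adjacency
graph of the blocks, each triangle contains an even number of edges between $X$
and $F^c$. Triangles generate the cycles modulo two, so the same holds for
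every cycle. However, there is a cycle which leaves $F$ only once, from $X$,
and returns through $Y$. This is a contradiction.

(i) By the assumption on $\Sk$, the blocks which are not deep form a connected
region. Thus, each component $U$ of the deep blocks has a connected complement,
and $U^+\setminus U=\partial(U^c)$ is connected. No block of $U^+$ meets $A$.
Hence, if $U$ meets $D$, then $U^+\subset D$ and
$U^+\setminus U\subset\Gamma$. This shows that $V^+\subset D$. It also shows
that a path in $D$ between two blocks of $\Gamma$ can be diverted around each
such $U$, so $\Gamma$ is connected.

(ii) A block of $D^+$ which is not full belongs to $D$. Thus, $D\setminus A$
and $D^c\setminus A$ are at distance more than $w$, and their energies add up
to $H(A^c)=H(A)$.

(iii) A block of $\Gamma\setminus\Sk$ is neither full nor deep, so it is mixed.
If $Q\subset\Gamma$ is mixed, the cube $Q^+$ contains nearest neighbours
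$x\notin A$ and $y\in A$, and $x\in D$ by (ii). Each such pair serves at most
$3^d$ blocks. We can take $c_0=3^{-d}\min_iJ(e_i)$.

\subsection{Proof of Lemma~\ref{cover}}
We grow and merge cubes, as in the ball construction of Jerrard~\cite{J} and
Sandier~\cite{S}. Moves (2) and (3) below are modelled on Almgren's truncation
and nucleation lemmas (see Chapter~29 of \cite{M}). Lengths and volumes are
counted in blocks.

Consider a family of cubes $K_i$, with union $K$, such that the $K_i^+$ are
disjoint. Let $\rho$ be the sum of the sides of the $K_i^+$, and set
\[
m=\#(F\setminus K),\qquad s=\#(\partial F\setminus K),\qquad
a=\#(F\cap K^+\setminus K),
\]
\[
k_i=\#(\partial F\cap K_i^+\setminus K_i),\qquad k=\max_ik_i ,
\]
with $k=0$ for the empty family. Let $m_0=\#F$ and $\rho_0=\kappa\Delta$, where
$\kappa\le1/2$ is a small constant depending on $\delta$. Each of the $\Delta$
layers meets $\partial F$, so $s\ge\Delta/2$ as long as $\rho\le\rho_0$.

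We start from the empty family, and stop as soon as
\begin{equation}\label{stop}
\max\big(\rho_0k^{1-1/d},\ a,\ m^{1-1/d}\big)\le\delta s .
\end{equation}
Until then, we make the first of the following moves which applies.
\begin{itemize}
\item[(1)] If $\rho_0k^{1-1/d}>\delta s$, replace one cube $K_i$ having $k_i=k$
by $K_i^+$.
\item[(2)] If $a\ge m^{1-1/d}$, replace every $K_i$ by $K_i^+$.
\item[(3)] Otherwise, add a cube of side $\lceil(2m)^{1/d}\rceil$ which
contains at least $c_\delta m$ blocks of $F\setminus K$.
\end{itemize}
After each move, as long as two of the $K_i^+$ intersect, we replace the two
cubes by a smallest cube containing both. This increases none of $\rho$, $m$
and $s$.

Let us check that (3) is possible. In that case, $m^{1-1/d}$ exceeds both $a$
and $\delta s$. Hence, $F\setminus K$ has at most $(1+1/\delta)m^{1-1/d}$
boundary blocks. Tile space by cubes $Q$ of side $\lceil(2m)^{1/d}\rceil$, and
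let $m_Q$ be the volume of $F\setminus K$ in $Q$. It is at most half the volume
of $Q$. By the isoperimetric inequality in a discrete cube~\cite{BL}, $Q$
contains at least $c\,m_Q^{1-1/d}$ boundary blocks of $F\setminus K$. Thus,
\[
m=\sum_Qm_Q\le\max_Qm_Q^{1/d}\ \sum_Qm_Q^{1-1/d}\le
C\delta^{-1}m^{1-1/d}\max_Qm_Q^{1/d},
\]
so that $m_Q\ge c_\delta m$ for some $Q$. This cube meets both $F\setminus K$
and its complement. Therefore, it meets $\partial F$, or it is merged with an
earlier cube. By induction, all the cubes of the family meet $\partial F$.

We now show that $\rho$ never exceeds $\rho_0$, by bounding the total effect of
the moves made while $\rho\le\rho_0$.

A move (3) adds at most $Cm^{1/d}$ to $\rho$, and multiplies $m$ by at most
$1-c_\delta$. These moves add at most $C_\delta m_0^{1/d}$ in all. Also, the
number of cubes is always at most $C_\delta\log(m_0/m)$.

A move (2) decreases $m^{1/d}$ by at least $1/d$. Hence, while
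$2^{-u-1}m_0<m\le2^{-u}m_0$, there are at most $C(2^{-u}m_0)^{1/d}$ such moves,
and each adds at most $C_\delta(u+1)$ to $\rho$. Summing over $u\ge0$ gives
again $C_\delta m_0^{1/d}$.

Finally, set $\alpha=1/(d-1)$. A move (1) adds $2$ to $\rho$, and increases
$s^{-\alpha}$ by at least
$\alpha ks^{-1-\alpha}\ge\alpha(\delta/\rho_0)^{1+\alpha}$. Before each move,
$s^{-\alpha}\le(\Delta/2)^{-\alpha}$. So there are at most
$1+C_\delta\kappa^\alpha\rho_0$ such moves.

Altogether, $\rho\le C_\delta m_0^{1/d}+C_\delta\kappa^\alpha\rho_0$. This is
at most $\rho_0$ if we take first $\kappa$ small, and then $\Delta/m_0^{1/d}$
large. Each move decreases $m$, so the procedure stops, with \eqref{stop} and
$s\ge\Delta/2$.

It remains to build the $T_i$. The shell $K_i^+\setminus K_i$ is connected, and
$k_i\ge1$ because $\partial F$ is connected. Thus, each component of
$F\cap K_i^+\setminus K_i$ contains a block of $\partial F$. Now, any $q$
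blocks in a cube of side $r$ lie in a connected subregion of at most
$Crq^{1-1/d}$ blocks: take the lines of a grid of mesh
$\lceil rq^{-1/d}\rceil$, and join each block to the grid. We apply this in
$K_i^+$, to the $k_i$ blocks of $\partial F$ in the shell and to the blocks of
$K_i$ containing an end of the walk. Adding $F\cap K_i^+\setminus K_i$, we
obtain a connected region $T_i$. By \eqref{stop},
\[
\#T\le a+C\rho_0k^{1-1/d}\le C\delta s .
\]

\end{document}
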